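# Flips of generalized pairs need not terminate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth complex projective threefold $X$ of Kodaira dimension zero and a nef $\mathbb R$-divisor $M$ on $X$ such that the generalized klt pair $(X,0,M)$ has no minimal model. Every $(K_X+M)$-minimal model program is infinite. This disproves the conjectures on termination of flips and on existence of minimal models for generalized pairs, in both the projective and the Kähler category. We also obtain an infinite sequence of generalized flips between smooth Calabi–Yau threefolds, and a generalized lc fourfold of general type whose adjoint divisor has no Zariski decomposition on any birational model.

## 1. Introduction

A generalized pair $(X,B,M)$, in the sense of Birkar and Zhang [BZ], consists of a variety $X$, a boundary $B$, and a nef $\mathbb R$-divisor $M$ on a birational model of $X$. It is *NQC* if $M$ is a non-negative combination of nef Cartier divisors. A basic goal of the theory is to show that the minimal model program (MMP) works for these pairs as it should for usual ones.

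Chen, Liu and Xie [CLX] proved vanishing theorems for NQC generalized lc pairs and deduced the base-point-free and contraction theorems. The NQC hypothesis was then removed from the cone and contraction theorems [CHLX]. Removing it matters because the Kähler MMP is built on generalized pairs whose nef part is an arbitrary nef class [DHY, HX].

The remaining question is whether the program ends. The best known results are the following.

* For klt pairs with arbitrary nef part, a minimal model exists if $K_X+B+M$ is big, or if it is pseudo-effective and $B+M$ is big. This is [BCHM, BZ] in the projective case and Hacon–Xie [HX] in the Kähler case.
* For NQC pairs, flips terminate in dimension three [CT]. For rational data, recent preprints give minimal models of pseudo-effective projective pairs in all dimensions [O1], and termination of flips on Kähler fourfolds [O2].
* For usual klt pairs, Hacon and Wang prove termination with scaling in the Kähler case with rational boundary [HW]. Hashizume proves termination of every MMP when the boundary is big [Has].
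* Hu [Hu] proves that a projective generalized klt pair has a minimal model if $K_X+B+M$ has a birational Zariski decomposition and either $M$ or $K_X+B+M$ is numerically equivalent to an effective divisor.

The following statements were conjectured in general.

* **(T)** There is no infinite sequence of flips of a compact Kähler generalized klt pair ([HX, §1, "Open problems"]; [HW, Conjecture 1.3] for lc pairs).
* **(E)** Such a pair has a minimal model if $K_X+B+M$ is pseudo-effective ([HX, §1, "Open problems"]).
* **(Z)** A projective generalized lc pair has a minimal model if $K_X+B+M$ has a birational Zariski decomposition ([Hu, Conjecture 1.1]).

As the November 2026 version of [Hu] notes, the existence of minimal models was unknown even for projective threefolds. We show that all three conjectures are false.

**Theorem A.** *There are a smooth projective threefold $X$ with $\kappa(X)=0$ and nef $\mathbb R$-divisors $M_\theta$ on $X$, for $\theta\in\mathbb C$, with the following properties. Let $t>0$ and consider the generalized klt pair $(X,0,tM_\theta)$.*

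1. *If $\theta\notin\mathbb Q(i)$, then $K_X+tM_\theta$ is pseudo-effective and has a Zariski decomposition with nef positive part $tM_\theta$. The pair has no weak lc model, projective or not, and hence no minimal model. Every $(K_X+tM_\theta)$-MMP contains an infinite sequence of flips.*
2. *If $\theta\in\mathbb Q(i)$, then every $(K_X+tM_\theta)$-MMP terminates.*

*Examples as in (1) exist in every dimension $n\ge3$.*

Dimension three is optimal, since surfaces have no flips. The failure does not come from singularities:

**Theorem B.** *The threefold $X$ is birational to a smooth projective Calabi–Yau threefold $X'$. For $\theta\notin\mathbb Q(i)$ and $0<t\ll1$, the generalized pair $(X',0,tM_\theta)$ is terminal, and every MMP for it is an infinite sequence of flips between smooth Calabi–Yau threefolds.*

For lc pairs, bigness does not help, and even the Zariski decomposition can fail to exist.

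**Theorem C.** *There are a smooth projective fourfold $Y$, a smooth prime divisor $B\subset Y$, and a nef and big $\mathbb R$-divisor $M_Y$ on $Y$ such that $K_Y+B+M_Y$ is big but has no birational Zariski decomposition. The generalized lc pair $(Y,B,M_Y)$ has no weak lc model.*

**The idea.** The canonical divisor of $X$ contains a surface $S$ carrying nef curve classes $\gamma_k$ with
$$K_X\cdot\gamma_k=S\cdot\gamma_k=-1,\qquad M\cdot\gamma_k\to0 .$$
These classes force any minimal model to contract $S$, and to do so along $M$-trivial curves. But $M$ is positive on all but finitely many curves of $S$.

**Sources of the ingredients.** Irrational nef classes on the square of an elliptic curve were used by Han and Liu [HL], following van Dobben de Bruyn, to disprove numerical non-vanishing without NQC. Hu [Hu] observed that a nef class on a rational surface can have arbitrarily small positive degree on $K$-negative extremal curves. Our threefold is a variant of Ueno's quotients (see [OT]). It was suggested by Lesieutre's non-uniruled threefold with infinitely many $K$-negative extremal rays [Les, Theorem 7.1]. Our proofs do not depend on the recent theorems listed above.

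## 2. An obstruction to minimal models

We work over $\mathbb C$. Divisors have real coefficients, and $\equiv$ denotes numerical equivalence. We identify a prime divisor with its strict transforms.

### 2.1. Definitions and standard facts

Let $(X,B,M)$ be a generalized pair, and let $p:W\to X$ be a resolution on which $M$ is given by a nef divisor $M_W$. Put $M_X=p_*M_W$ and write
$$K_W+B_W+M_W=p^*(K_X+B+M_X).$$
The log discrepancy of a prime divisor $Q\subset W$ is $a(Q,X,B,M)=1-\operatorname{mult}_QB_W$. The terms lc, klt and terminal are defined from these numbers as usual. If $M$ is a nef divisor on $X$ itself, they are the log discrepancies of $(X,B)$.

Let $\phi:X\dashrightarrow X^m$ be a birational map to a normal variety. Let $B^m$ be the sum of $\phi_*B$ and the reduced $\phi^{-1}$-exceptional divisor. Then $X^m$ is a *weak lc model* if $K_{X^m}+B^m+M_{X^m}$ is nef and
$$a(Q,X,B,M)\le a(Q,X^m,B^m,M)$$
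for every $\phi$-exceptional divisor $Q$. As in [HX], we also allow $X^m$ to be a normal compact complex space on which the adjoint class is a nef Bott–Chern class. Every minimal model, or log terminal model, is a weak lc model.

We use the *negativity lemma* [KM, Lemma 3.39]: if $q$ is a projective birational morphism of normal varieties, $-F$ is $q$-nef and $q_*F\ge0$, then $F\ge0$. It also holds for projective bimeromorphic morphisms of normal complex spaces.

The MMP can be run for any projective $\mathbb Q$-factorial generalized klt pair [BZ, §4]. Indeed, for any ample $A$ there is a klt pair $(X,\Theta)$ with $K_X+\Theta\sim_{\mathbb R}K_X+B+M_X+A$. So, by [BCHM], every negative extremal ray can be contracted, and the flip exists if the contraction is small. Divisorial contractions and flips preserve $\mathbb Q$-factoriality and pseudo-effectivity, and do not decrease log discrepancies. A pseudo-effective pair has no Mori fibre contraction, and divisorial contractions lower the Picard number. Therefore:

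$(*)$ *If such a pair is pseudo-effective and has no weak lc model, then every MMP for it continues forever, and all but finitely many steps are flips.*

Let $D$ be a pseudo-effective divisor on a smooth projective variety $X$, and let $A$ be ample. Following Nakayama [Nak, Chapter III], for a prime divisor $Q\subset X$ put
$$\sigma_Q(D)=\lim_{\varepsilon\downarrow0}\ \inf\{\operatorname{mult}_QN : 0\le N\equiv D+\varepsilon A\}.$$
Set $N_\sigma(D)=\sum_Q\sigma_Q(D)Q$ and $P_\sigma(D)=D-N_\sigma(D)$. We say that $D$ has a *Zariski decomposition* if $P_\sigma(D)$ is nef. It has a *birational Zariski decomposition* if its pullback to some smooth projective birational model has a Zariski decomposition.

**Lemma 2.1.** *Let $p:W\to X$ be a birational morphism of smooth projective varieties. Suppose $p^*D\equiv P+N$ with $P$ nef and $N\ge0$. Then $\sigma_Q(D)\le\operatorname{mult}_QN$ for every prime divisor $Q\subset X$.*

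*Proof.* Choose a $p$-exceptional divisor $F$ with $p^*A-F$ ample. The ample divisor $P+\varepsilon(p^*A-F)$ is numerically equivalent to some $N'\ge0$ not containing $Q$. Then $p_*(N+N')\equiv D+\varepsilon A$ is effective and has multiplicity $\operatorname{mult}_QN$ along $Q$. ∎

### 2.2. The obstruction

In this subsection $X$ is smooth and projective, $(X,B)$ is lc, $M$ is a nef divisor on $X$, and $D=K_X+B+M$.

**Lemma 2.2.** *Let $X^m$ be a weak lc model of $(X,B,M)$. There are a common resolution $p:W\to X$, $q:W\to X^m$ with $W$ projective, and a divisor $F$ on $W$, such that:*

1. *$P=p^*D-F$ is nef and has degree zero on every curve contracted by $q$;*
2. *$F$ is effective and $q$-exceptional;*
3. *if $D\equiv P'+N'$ with $P'$ nef and $N'\ge0$, then $F\le p^*N'$.*

*Proof.* By Hironaka's theorem we can resolve $X\dashrightarrow X^m$ by blowing up $X$, so $W$ is projective. Put
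$$F=\sum_{Q\subset W}\big(a(Q,X^m,B^m,M)-a(Q,X,B,M)\big)Q .$$
Then $P$ represents $q^*(K_{X^m}+B^m+M_{X^m})$, which gives (1).

The definition of a weak lc model gives $p_*F\ge0$. Also $-F$ is $p$-nef, so $F\ge0$. Let $Q$ be a divisor on $X^m$. If $Q$ is also a divisor on $X$, its two log discrepancies agree. Otherwise $a(Q,X^m,B^m,M)=0$. In both cases $\operatorname{mult}_QF\le0$, which proves (2).

For (3), put $F'=p^*N'-F\equiv P-p^*P'$. Then $-F'$ is $q$-nef and $q_*F'=q_*p^*N'\ge0$. Hence $F'\ge0$. ∎

**Proposition 2.3.** *Suppose $D\equiv L+\Delta$ with $L$ nef and $\Delta\ge0$. Suppose $\Delta$ has a component $S$ such that:*

* (a) *$\sigma_S(D)=\operatorname{mult}_S\Delta>0$;*
* (b) *there is a proper closed subset $\Sigma\subset S$ with $L\cdot\Gamma>0$ for every irreducible curve $\Gamma\subset S$ not contained in $\Sigma$.*

*Then $(X,B,M)$ has no weak lc model.*

*Proof.* Suppose it has one, and take $p,q,F,P$ as in Lemma 2.2. By part (3), $F'=p^*\Delta-F$ is effective, and $P\equiv p^*L+F'$.

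By Lemma 2.1 and (a), $\operatorname{mult}_SF\ge\operatorname{mult}_S\Delta>0$. So the strict transform $\widetilde S\subset W$ is $q$-exceptional and is not a component of $F'$.

Choose a point $x\in\widetilde S$ outside $\operatorname{Supp}F'\cup\operatorname{Exc}(p)\cup p^{-1}(\Sigma)$. The fibre of $q|_{\widetilde S}$ through $x$ is projective and has positive dimension at $x$. It therefore contains an irreducible curve $\Gamma$ through $x$. By the choice of $x$, we have $F'\cdot\Gamma\ge0$, and $p(\Gamma)$ is a curve in $S$ not contained in $\Sigma$. Hence
$$0=P\cdot\Gamma=p^*L\cdot\Gamma+F'\cdot\Gamma>0,$$
a contradiction. ∎

## 3. The example

### 3.1. The threefold

Let $E=\mathbb C/\mathbb Z[i]$, and let $T=E\times E$ with coordinates $z_1,z_2$. Let $C$ be the smooth plane quartic with affine equation $y^4=x^4-1$. Let $c_1,\dots,c_4$ be its points with $y=0$. At each $c_j$ the function $y$ is a local coordinate. The holomorphic form $dx/y^2$ has divisor $c_1+\dots+c_4$.

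The cyclic group $G=\langle g\rangle$ of order four acts on $T\times C$ by
$$g(z_1,z_2,x,y)=(iz_1,iz_2,x,iy).$$
The points with non-trivial stabilizer form the finite set
$$Z=T[2]\times\{c_1,\dots,c_4\}.$$
Write $Z=Z_4\sqcup Z_2$ according to the order of the stabilizer. The points $(0,c_j)$ lie in $Z_4$. At every point of $Z$, the stabilizer acts on the tangent space by scalars.

Let $V\to T\times C$ be the blow-up of $Z$, with exceptional planes $\Pi_z$ for $z\in Z$. Let $r:V\to T$ be the projection, and define
$$\pi:V\to X:=V/G .$$
Near a point of $\Pi_z$, the stabilizer of $z$ acts in suitable coordinates by $(u,s_1,s_2)\mapsto(\zeta u,s_1,s_2)$, where $\Pi_z=\{u=0\}$. So $X$ is a smooth projective threefold. The map $\pi$ is ramified exactly along the planes $\Pi_z$, with index $m$ for $z\in Z_m$.

Let $T_j\subset V$ be the strict transform of $T\times\{c_j\}$. It is the blow-up of $T$ at $T[2]$. Write $e_\tau$, for $\tau\in T[2]$, for its exceptional curves. They are cut out by the planes $\Pi_{(\tau,c_j)}$. Since $T_j+\sum_\tau\Pi_{(\tau,c_j)}$ is a fibre of $V\to C$,
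$$T_j|_{T_j}\sim-\sum_{\tau\in T[2]}e_\tau. \tag{3.1}$$
Put $S_j=\pi(T_j)$ and $R_z=\pi(\Pi_z)$. Then $\pi^*S_j=T_j$.

The form $\Omega=dz_1\wedge dz_2\wedge dx/y^2$ is $G$-invariant. Its divisor on $V$ is $\sum_jT_j+3\sum_z\Pi_z$. For $z\in Z_m$, the induced form on $X$ therefore vanishes along $R_z$ to order $4/m-1$. Thus
$$K_X\sim\Delta:=\sum_{j=1}^4S_j+\sum_{z\in Z_2/G}R_z,\qquad \pi^*\Delta=\sum_{j=1}^4T_j+2\sum_{z\in Z_2}\Pi_z. \tag{3.2}$$

The eigenvalues of $g^*$ on the basis $dx/y^3$, $x\,dx/y^3$, $dx/y^2$ of $H^0(C,K_C)$ are $i,i,-1$. So $T\times C$ has no non-zero invariant holomorphic $1$-forms or $2$-forms, and
$$H^1(X,\mathcal O_X)=H^2(X,\mathcal O_X)=0 .$$
The same holds on every model reached by an MMP, since these models have rational singularities. All real $(1,1)$-classes on them are therefore divisor classes, so the projective steps below are also steps of the Kähler MMP.

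### 3.2. The nef divisors

The abelian surface $T$ has Picard number four, so every real $(1,1)$-class on it is the class of an $\mathbb R$-divisor. For $\theta\in\mathbb C$ put
$$\ell_\theta=z_1-\theta z_2,\qquad \alpha_\theta=\Big[\tfrac i2\,d\ell_\theta\wedge d\bar\ell_\theta\Big].$$
The form is semipositive and invariant under multiplication by $i$. So $\alpha_\theta$ is nef and $G$-invariant.

Choose a divisor $D_\theta$ of class $\alpha_\theta$ and set $M_\theta=\frac14\pi_*r^*D_\theta$. Then
$$\pi^*M_\theta\equiv r^*\alpha_\theta, \tag{3.3}$$
so $M_\theta$ is nef. For example, one can take
$$D_{\sqrt2}=(1-\sqrt2)\{z_1=0\}+(2-\sqrt2)\{z_2=0\}+\sqrt2\,\{z_1=z_2\}.$$

**Lemma 3.1.** *Let $\theta\notin\mathbb Q(i)$.*

1. *$\alpha_\theta\cdot\Gamma>0$ for every irreducible curve $\Gamma\subset T$.*
2. *There are pairwise distinct elliptic curves $E_k\subset T$ through $0$ with $\alpha_\theta\cdot E_k\to0$.*

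*Proof.* The hypothesis says that $\ell_\theta$ is injective on the lattice $\Lambda=\mathbb Z[i]^2$.

(1) If $\alpha_\theta\cdot\Gamma=0$, then $d\ell_\theta$ vanishes on the normalization $\Gamma^\nu$. The image of $\pi_1(\Gamma^\nu)$ in $\Lambda$ then lies in $\ker\ell_\theta$, so it is zero. Hence $\Gamma^\nu\to T$ lifts to $\mathbb C^2$ and is constant, which is absurd.

(2) The subgroup $\ell_\theta(\Lambda)\subset\mathbb C$ has rank four, so it is not discrete. Thus there are non-zero $(a,b)\in\Lambda$ with $|a-\theta b|$ arbitrarily small. The image of $E\to T$, $z\mapsto(az,bz)$, is an elliptic curve through $0$. Its $\alpha_\theta$-degree is positive and at most $|a-\theta b|^2$. Choose a sequence whose degrees decrease strictly to zero. ∎

### 3.3. The Zariski decomposition

**Proposition 3.2.** *If $\theta\notin\mathbb Q(i)$ and $t\ge0$, then $N_\sigma(K_X+tM_\theta)=\Delta$.*

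*Proof.* Put $D=K_X+tM_\theta\equiv tM_\theta+\Delta$. Lemma 2.1 gives $N_\sigma(D)\le\Delta$. We prove the reverse inequality for each component of $\Delta$.

*The components $S_j$.* On the blow-up of $T$ at $0$, consider the class
$$\gamma_k=(\text{pullback of }E_k+E_{k+1})-e_0 .$$
It is represented by the effective divisor $\widetilde E_k+\widetilde E_{k+1}+e_0$. It has degree $E_k\cdot E_{k+1}-1\ge0$ on each of the first two components and degree $1$ on $e_0$. So it is nef.

Pull $\gamma_k$ back to $T_j$. There $\gamma_k\cdot e_0=1$, and $\gamma_k\cdot e_\tau=0$ for $\tau\ne0$. The plane $\Pi_{(0,c_j)}$ does not occur in $\pi^*\Delta$. So (3.1), (3.2) and (3.3) give
$$T_j\cdot\gamma_k=-1,\qquad \pi^*K_X\cdot\gamma_k=-1,\qquad \pi^*M_\theta\cdot\gamma_k=\eta_k,$$
where $\eta_k=\alpha_\theta\cdot(E_k+E_{k+1})\to0$.

Let $A$ be ample, let $0\le N\equiv D+\varepsilon A$, and put $\nu=\operatorname{mult}_{S_j}N$. The divisor $\pi^*N-\nu T_j$ is effective and does not contain $T_j$. It therefore has non-negative degree on $\gamma_k$, which gives
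$$\nu\ge1-t\eta_k-\varepsilon\,(\pi^*A\cdot\gamma_k). \tag{3.4}$$
Letting $\varepsilon\to0$ and then $k\to\infty$ gives $\sigma_{S_j}(D)\ge1$.

*The components $R_z$.* Let $z\in Z_2$ lie over $c_j$, and put $\mu=\operatorname{mult}_{R_z}N$. A line $l\subset\Pi_z$ satisfies $T_j\cdot l=1$, $\Pi_z\cdot l=-1$ and $\pi^*D\cdot l=-1$. The divisor $\pi^*N-\nu T_j-2\mu\Pi_z$ is effective and does not contain $\Pi_z$. Intersecting it with $l$ gives
$$2\mu\ge1+\nu-\varepsilon\,(\pi^*A\cdot l).$$
Combining this with (3.4) and taking the same limits gives $\sigma_{R_z}(D)\ge1$. ∎

The case $t=0$ shows that every member of $|mK_X|$ contains $m\Delta$, and hence equals $m\Delta$. So $\kappa(X)=0$.

## 4. Proofs of Theorems A and B

### Proof of Theorem A

(1) By Proposition 3.2, $P_\sigma(K_X+tM_\theta)\equiv tM_\theta$ is nef.

Apply Proposition 2.3 with $B=0$, $L=tM_\theta$, $S=S_1$ and $\Sigma=\pi(\bigcup_\tau e_\tau)$. Condition (a) is Proposition 3.2. A curve in $S_1$ not contained in $\Sigma$ is the image of a curve in $T_1$ that $r$ does not contract. So (b) follows from (3.3) and Lemma 3.1(1).

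Hence there is no weak lc model. By $(*)$, every MMP contains an infinite sequence of flips.

(2) Write $\theta=a/b$ with $a,b\in\mathbb Z[i]$. Then $\alpha_\theta$ is a positive multiple of the fibre class of the map $T\to E$, $(z_1,z_2)\mapsto bz_1-az_2$. This map is $G$-equivariant, so it induces a morphism $X\to E/G\cong\mathbb P^1$. The divisor $M_\theta$ is numerically a positive multiple of a fibre of this morphism.

Hence $tM_\theta\equiv\Theta$ for a klt pair $(X,\Theta)$. Every $(K_X+tM_\theta)$-MMP is then a $(K_X+\Theta)$-MMP. It terminates because flips of klt threefold pairs terminate [Sho].

*Higher dimensions.* Let $\theta\notin\mathbb Q(i)$. Let $U$ be an abelian variety of dimension $n-3$, with an ample divisor $H_U$. On $X\times U$ put
$$L=t\,(\mathrm{pr}_1^*M_\theta+\mathrm{pr}_2^*H_U).$$
Then $\kappa(X\times U)=0$ and $K_{X\times U}+L\equiv L+\Delta\times U$.

Let $Q$ be a component of $\Delta$. The multiplicity of an effective divisor along $Q\times U$ equals the multiplicity along $Q$ of its restriction to a general $X\times\{u\}$. So Proposition 3.2 and Lemma 2.1 give $N_\sigma(K_{X\times U}+L)=\Delta\times U$.

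The divisor $L$ is positive on every curve in $S_1\times U$ not contained in $\Sigma\times U$. Proposition 2.3 and $(*)$ now apply to $(X\times U,0,L)$. ∎

### Proof of Theorem B

*Step 1: a smooth Calabi–Yau model.* We identify $X$ birationally with a fibre product of the kind studied by Schoen [Sch].

Write $E$ as $v^2=u^3+u$, with $i$ acting by $(u,v)\mapsto(-u,iv)$. The invariant functions $\bar u=uy^2$ and $\bar v=vy^3$ on $E\times C$ satisfy
$$\bar v^2=\bar u^3+(x^4-1)\bar u .$$
Let $J\to\mathbb P^1$ be the relatively minimal elliptic surface with this equation. It is rational, $-K_J$ is the class of a fibre, and its singular fibres are four fibres of type III. It has the automorphism $\iota(\bar u,\bar v)=(-\bar u,i\bar v)$ over $\mathbb P^1$.

The function field of $J\times_{\mathbb P^1}J$ lies in $\mathbb C(T\times C)^G$, and adjoining $y$ to it gives $\mathbb C(T\times C)$. Comparing degrees shows that $X$ is birational to $J\times_{\mathbb P^1}J$. By adjunction in $J\times J$, this fibre product has trivial canonical sheaf. It is smooth except at four points, one over each root of $x^4-1$.

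Near such a root put $s=x^4-1$, $b=\bar v/\bar u$ and $a=2\bar u-b^2$. Then $(a,b)$ are coordinates on $J$ at the singular point of the fibre, and
$$4s=b^4-a^2,\qquad \iota(a,b)=(-a,-ib).$$
So the singularity of the fibre product is
$$(a'-a)(a'+a)=l_0l_1l_2l_3,\qquad l_k=b'-(-i)^kb .$$
The graph of $\iota^k$ is the plane $\{a'=(-1)^ka,\ l_k=0\}$.

Blowing up the graph of $\iota^0$ is a small modification. One chart is smooth, and the other has an equation of the same shape with the factor $l_0$ removed. Blowing up the strict transforms of the graphs of $\iota$ and $\iota^2$ removes $l_1$ and $l_2$ in the same way.

We obtain a projective small resolution $X'$ with $K_{X'}\sim0$. It is birational to $X$, so $h^1(\mathcal O_{X'})=h^2(\mathcal O_{X'})=0$.

The nowhere vanishing $3$-form on $X'$ is regular on the smooth variety $X$. It therefore vanishes along every divisor exceptional over $X$. So $X\dashrightarrow X'$ extracts no divisors.

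*Step 2: the MMP.* Put $M=M_\theta$. On a common resolution $p:W\to X$, $q:W\to X'$, write
$$K_W+tp^*M=q^*(K_{X'}+tM_{X'})+F_t .$$
The divisor $F_t$ is $q$-exceptional and depends affinely on $t$. Every $q$-exceptional divisor has positive coefficient in $F_0$, and hence in $F_t$ for small $t$. For such $t$, the pair $(X',0,tM)$ is terminal.

Suppose an MMP for this pair ended with a minimal model $X''$. The map $X\dashrightarrow X''$ would extract no divisors. For every prime divisor $Q\subset X$ we would have
$$a(Q,X,0,tM)=1\le a(Q,X',0,tM)\le a(Q,X'',0,tM).$$
So $X''$ would be a weak lc model of $(X,0,tM)$, contradicting Theorem A. The pair is pseudo-effective, so every MMP is infinite.

On each model, the trace of $M$ is the pushforward of a nef divisor from a resolution. By the negativity lemma, its pullback is that nef divisor plus an effective exceptional divisor. So the curves on which it is negative lie in a closed subset of codimension at least two. Since the canonical divisor stays trivial, every step is a flip for the generalized pair and a flop for the underlying variety. Threefold flops preserve smoothness [KM, Theorem 6.15]. ∎

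## 5. Proof of Theorem C

Put $M=M_{\sqrt2}$, $M'=M_{-\sqrt2}$ and $\bar S=S_1+\dots+S_4$. Fix an ample Cartier divisor $H$ on $X$ with $H-M'$ nef.

**Lemma 5.1.** *There are numbers $\varepsilon_k,\delta_k\in(0,1)$ with $\delta_k/\varepsilon_k\to\infty$ such that $M+\varepsilon_kH+\delta_k\bar S$ is nef.*

*Proof.* Choose a very ample divisor $A_T$ on $T$ such that $\mathcal I_{T[2]}(A_T)$ is globally generated. The divisor $c_1+\dots+c_4\sim K_C$ is base-point-free. The ideal $\mathcal I_Z$ is the sum of the pullbacks of $\mathcal I_{T[2]}$ and $\mathcal O_C(-\sum c_j)$. Hence
$$\mathcal I_Z\otimes\big(\mathcal O_T(A_T)\boxtimes\mathcal O_C(\textstyle\sum c_j)\big)$$
is globally generated. It follows that $r^*A_T+\sum_jT_j$ is nef on $V$.

The class $\alpha_{\sqrt2}+\alpha_{-\sqrt2}$ is ample, because its Hermitian form is $2|z_1|^2+4|z_2|^2$. So $\bar S+c(M+M')$ is nef for some $c\ge1$.

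The automorphism $(z_1,z_2)\mapsto(z_1-2z_2,\,z_2-z_1)$ of $T$ multiplies $\ell_{\pm\sqrt2}$ by $1\pm\sqrt2$. It commutes with $G$ and preserves $T[2]$. So it induces an automorphism $\varphi$ of $X$ with
$$\varphi^*\bar S=\bar S,\qquad \varphi^*M\equiv\lambda M,\qquad \varphi^*M'\equiv\lambda^{-1}M',\qquad \lambda=(1+\sqrt2)^2 .$$
Thus $\bar S+c(\lambda^kM+\lambda^{-k}M')$ is nef for all $k\ge1$. Divide by $c\lambda^k$, and take $\varepsilon_k=\lambda^{-2k}$ and $\delta_k=c^{-1}\lambda^{-k}$. ∎

Let $f:Y=\mathbb P_X(\mathcal O_X\oplus\mathcal O_X(H))\to X$. Its tautological class $\xi$ is nef and big. Let $B\cong X$ be the section with $B\sim\xi-f^*H$ and $\xi|_B\sim0$.

Put $M_Y=f^*M+2\xi$, which is nef and big. Since $K_Y\sim f^*(K_X+H)-2\xi$,
$$D:=K_Y+B+M_Y\equiv f^*(K_X+M)+\xi .$$
So $D$ is big. It has the following decompositions into a nef part and an effective part:
$$D\equiv(f^*M+\xi)+N_0,\qquad N_0=f^*\Delta,$$
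and, for $k\ge1$,
$$D\equiv\big(f^*(M+\varepsilon_kH+\delta_k\bar S)+(1-\varepsilon_k)\xi\big)+N_k,\qquad N_k=\varepsilon_kB+f^*(\Delta-\delta_k\bar S).$$

Suppose that $D$ has a birational Zariski decomposition, or that $(Y,B,M_Y)$ has a weak lc model. By Lemma 2.1 in the first case and Lemma 2.2 in the second, there is a birational morphism $h:W\to Y$, with $W$ smooth and projective, such that
$$h^*D\equiv P+N,\qquad P\text{ nef},\qquad 0\le N\le h^*N_k\ \text{ for all }k\ge0. \tag{5.1}$$
These conditions persist under pullback. So we may assume that the strict transform $\widetilde B$ of $B$ is smooth.

Regard $S=S_1$ as a divisor in $B$, and let $\widetilde S\subset\widetilde B$ be its strict transform. The local ring $\mathcal O_{Y,S}$ is regular of dimension two. Let $s_1,s_2$ be parameters defining $B$ and $f^{-1}(S)$. For an integer $w\ge1$, let $v_w$ be the monomial valuation with $v_w(s_1)=w$ and $v_w(s_2)=1$. We prove contradictory bounds for $v_w(N)$.

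*Upper bound.* By (5.1),
$$v_w(N)\le v_w(N_k)=w\varepsilon_k+1-\delta_k\qquad(k\ge1).$$
Since $\delta_k/\varepsilon_k\to\infty$, this gives
$$v_w(N)<1\quad\text{for every }w. \tag{5.2}$$

*Lower bound.* Since $N\le h^*N_0$, the divisor $N$ does not contain $\widetilde B$. Restricting (5.1) to $\widetilde B$ writes the pullback of $K_X+M$ numerically as a nef divisor plus the effective divisor $N|_{\widetilde B}$. Lemma 2.1 and Proposition 3.2 give
$$\operatorname{mult}_{\widetilde S}(N|_{\widetilde B})\ge1. \tag{5.3}$$

We claim that $v_w(N)$ equals this multiplicity for $w\gg0$. An element of $\mathcal O_{Y,S}$ not divisible by $s_1$ has the form $(\text{unit})\,s_2^m+s_1a$, so it has value $m$ for $w>m$. An element divisible by $s_1$ has value at least $w$. Taking quotients, we obtain the following for any rational function $\psi$ regular at the generic point of $B$:

* if $\psi|_B\ne0$, then $v_w(\psi)=\operatorname{ord}_S(\psi|_B)$ for $w\gg0$;
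* if $\psi|_B=0$, then $v_w(\psi)>0$ for $w\gg0$.

Choose an affine open set $W^\circ\subset W$ containing the generic point of $\widetilde S$, on which every component of $N$ is principal. Apply the two statements to finitely many generators of the algebra $\mathcal O(W^\circ)$. This shows that $v_w$ has a centre on $W^\circ$ for $w\gg0$. Applying the first statement to the local equations of the components of $N$ then proves the claim.

By (5.3), $v_w(N)\ge1$ for $w\gg0$. This contradicts (5.2). ∎

## 6. What remains

Our counterexamples use the irrationality of the nef part in an essential way, as Theorem A(2) shows. They do not contradict termination of flips for usual pairs or for NQC generalized pairs. They show that the NQC hypothesis, which is unnecessary for the cone and contraction theorems, cannot simply be dropped from termination or from the existence of minimal models.

One natural weakening of (E) is not ruled out by Theorems A and C.

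**Question.** If $(X,B,M)$ is a generalized *klt* pair and $K_X+B+M_X$ is pseudo-effective, does it have a birational Zariski decomposition?
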